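\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Blow-up of smooth solutions of the incompressible porous medium equation in every domain and every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
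In every nonempty open set $\Omega\subset\R^d$, $d\ge2$, we construct solutions of the unforced incompressible porous medium equation that start from $C_c^\infty(\Omega)$ data and blow up in finite time. The density stays away from the boundary. The singular set can be any prescribed finite set, or a compact set of Hausdorff dimension $d$. The gradient grows like $(T-t)^{-1+o(1)}$, while every $W^{1,q}$ norm with $q<\infty$ stays bounded. We also show that monotone Rayleigh--Taylor unstable stratifications have arbitrarily small smooth perturbations that blow up. Unforced finite-energy blow-up was previously known for Lipschitz data on certain wedges and for smooth data on the torus.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\e=e_d$ be the upward unit vector. Let $\Omega$ be a nonempty open subset of $\R^d$, or the torus $\T^d=(\R/2\pi\Z)^d$. The incompressible porous medium (IPM) equation is
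\begin{equation}\label{IPM}
\p_t\rho+u\cdot\nabla\rho=0,\qquad u=-\rho\e-\nabla p,\qquad \dv u=0,\qquad u\cdot n|_{\p\Omega}=0 .
\end{equation}
As usual, the last three conditions mean that $u=-\PP_\Omega(\rho\e)$. Here $\PP_\Omega$ is the $L^2$-orthogonal projection onto the closure of the divergence-free fields in $C_c^\infty(\Omega)$. This requires no regularity of $\p\Omega$.

A \emph{smooth solution} on a time interval $I$ is a solution $\rho\in C^\infty(I\times\Omega)$ whose support stays in a compact subset of $\Omega$ on each compact subinterval. Its velocity has finite energy and is smooth in $\Omega$. Smooth solutions are unique, because $|\frac{d}{dt}\|\rho-\tilde\rho\|_{L^2}|\le\|\nabla\rho\|_{L^\infty}\|\rho-\tilde\rho\|_{L^2}$.

\subsection{The best previous results}

Dembski \cite{De} proved blow-up on certain planar wedges of opening less than $\pi$; the opening can be taken arbitrarily close to $\pi$. His densities are compactly supported and vanish on the boundary. They are only Lipschitz at the vertex, which is where the singularity forms.

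With a smooth source in the transport equation, blow-up from smooth data was proved on $\R^2$ by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Alp\"oge, Buckmaster and Coiculescu \cite{ABC} obtained, on $\T^2$, a source that is also smooth in time. For infinite-energy singularities see \cite{CPT}.

The strongest results for the unforced equation are due to Zheng \cite{Zh} and Dai \cite{Da}. Each constructs an odd datum in $C^\infty(\T^2)$ whose solution satisfies $\p_2\rho(t,0)\to\infty$ in finite time. Zheng also proves that $\rho(t)$ converges in $C^\alpha$, for all $\alpha<1$, at the blow-up time. Both constructions start from a periodic stationary solution and use oddness to keep a particle at the origin. Their main theorems give neither a rate nor the singular set. To my knowledge, unforced blow-up from smooth finite-energy data was not known in $\R^2$, in $\R^3$, or in a domain with boundary.

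\subsection{New results}

\begin{theorem}\label{main}
Let $d\ge2$ and let $\Omega$ be as above. Let $T>0$ and let $S\subset\Omega$ be finite and nonempty. There is a smooth solution $\rho$ of \eqref{IPM} on $[0,T)$, supported in one compact subset of $\Omega$ for all $t<T$, with the following properties.
\begin{enumerate}
\item[(a)] For every open set $\mathcal U\subset\Omega$ that meets $S$,
\[
\|\nabla\rho(t)\|_{L^\infty(\mathcal U)}=(T-t)^{-1+o(1)}\quad\text{as }t\uparrow T,\qquad \int_0^T\|\nabla\rho(t)\|_{L^\infty(\mathcal U)}\,dt=\infty .
\]
\item[(b)] $\rho\in C([0,T];W^{1,q}(\Omega))$ for all $1\le q<\infty$. All spatial derivatives of $\rho$ extend continuously to $([0,T]\times\Omega)\setminus(\{T\}\times S)$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] Let $(\bar\rho,\bar u)$ be a smooth solution on $[0,T]$, for instance $\bar\rho=0$. Suppose that each trajectory $z$ of $\bar u$ with $z(T)\in S$ stays in $\Omega$ on $[0,T]$ and that, in the operator norm,
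\begin{equation}\label{angle}
\int_0^T|\nabla\bar u(t,z(t))|\,dt<\pi/2 .
\end{equation}
Then, for any given $q<\infty$, we can make $\sup_t\|\rho(t)-\bar\rho(t)\|_{W^{1,q}}$ arbitrarily small.
\item[(d)] There are also such solutions for which (a) and (b) hold with $S$ replaced by a compact set of Hausdorff dimension $d$, contained in any given neighbourhood of $S$.
\end{enumerate}
\end{theorem}

This extends the blow-up theorem of \cite{De} to all wedges, and from Lipschitz to $C^\infty$ densities (see Remark \ref{wedge}). It extends the blow-up of \cite{Zh,Da} to the plane, the half-plane, bounded domains, and compactly supported data in $\R^3$.

Every $C_c^\infty$ datum has a smooth solution satisfying the hypothesis of (c) for small $T$. So the data that blow up, at given points and arbitrarily soon, are $W^{1,q}$-dense in $C_c^\infty(\Omega)$. The exponent in (a) is the smallest one compatible with the divergence of the integral, which is the usual blow-up criterion \cite{CGO}.

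The second result concerns stratified equilibria $b(x_d)$. For $\rho=b(x_d)+\varrho$, the hydrostatic part is absorbed in the pressure, so $u=-\PP_\Omega(\varrho\e)$. We write $H^\infty=\bigcap_mH^m$.

\begin{theorem}\label{RT}
Let $b\in C^\infty(\R)$ be nonconstant, with $b'\ge0$ and with $b'$ and all its derivatives bounded. For every $m$ there are $\varrho_0\in H^\infty(\R^d)$, arbitrarily small in $H^m$, with the following property. The solution of \eqref{IPM} on $\R^d$ with datum $b(x_d)+\varrho_0$ satisfies, for some finite $T$,
\[
\rho-b(x_d)\in C([0,T);H^\infty),\qquad \|\nabla\rho(t)\|_{L^\infty}=(T-t)^{-1+o(1)}\quad\text{as }t\uparrow T.
\]
For $b(x_d)=x_d$ the same holds in the channel $\T^{d-1}\times(0,\pi)$.
\end{theorem}

Nonlinear instability of stratified states was known \cite{KY,BMN}; here the instability produces a singularity. In contrast, the state $-x_2$ is asymptotically stable \cite{El}. We make no claim that our singularities are stable.

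\subsection{Method and credit}

The cascade of layers, each rotated and amplified by the previous one, is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. A one-sided bound on the pressure Hessian was used for the Euler equations in \cite{OA} and adapted to IPM in \cite{Zh,Da}. From \cite{Zh,Da} we take the asymmetric profile, the displacement estimate behind Lemma \ref{poly}(ii), the two-dimensional form of the ray computation in Lemma \ref{ray}, and the structure of the two-scale expansion. We reprove what we use.

The new ingredients are as follows.
\begin{itemize}
\item We prescribe the density \emph{at the blow-up time} by an explicit series, and solve the full nonlinear problem backward. The backward solution becomes smooth instantly.
\item The one-sided pressure bound gives polynomial a priori bounds on all Sobolev norms of a solution (Lemma \ref{poly}(iv)). Expansions of fixed order then suffice, in place of the Gevrey expansions of \cite{Zh,Da}.
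\item We control each layer along all trajectories from its core, without using symmetry.
\item An arbitrary boundary is replaced by a smoothing operator (Lemma \ref{domain}).
\end{itemize}

\section{Time reversal and removal of the boundary}\label{sec:model}

Let $\D$ be $\R^d$ or $\T^d$, and put $\PP=\PP_\D$. Fix $s=d+3$, so that $H^s\subset W^{2,\infty}$. We write $(\nabla u)_{ij}=\p_ju_i$, $\hat\xi=\xi/|\xi|$ and $\Pi_\xi=I-\hat\xi\otimes\hat\xi$. Inequalities between symmetric matrices are in the sense of quadratic forms.

Call a linear operator $R$ from scalars to vector fields \emph{smoothing} if $\dv Rg=0$ for all $g$ and $R:H^{-m}(\D)\to H^m(\D)$ is bounded for every $m$. Put
\[
Bg=\PP(g\e)+Rg .
\]

\begin{lemma}\label{domain}
Let $\Omega\subset\R^d$ be open and $\Sigma\subset\Omega$ compact. There is a smoothing operator $R$ on $\R^d$ such that $\PP_\Omega(g\e)=Bg$ in the interior of $\Sigma$ whenever $g\in L^2$ is supported in $\Sigma$.
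\end{lemma}

\begin{proof}
Regard $\PP_\Omega$ as an orthogonal projection in $L^2(\R^d;\R^d)$, extending fields by zero. The operator $\Lambda=\PP_\Omega-\PP$ is self-adjoint and annihilates the divergence-free fields in $C_c^\infty(\Omega)$. So for every $F\in L^2$, the field $\Lambda F$ is curl-free in $\Omega$. It is also divergence-free in $\R^d$, and hence harmonic in $\Omega$.

Let $J$ be convolution with a radial mollifier of radius less than $\dist(\Sigma,\p\Omega)$. By the mean value property, $J\Lambda F=\Lambda F$ on $\Sigma$ for every $F\in L^2$. If $F$ and $F'$ are supported in $\Sigma$, then
\[
\langle J\Lambda JF,F'\rangle=\langle\Lambda JF,F'\rangle=\langle F,J\Lambda F'\rangle=\langle F,\Lambda F'\rangle=\langle\Lambda F,F'\rangle .
\]
Take $Rg=J\Lambda J(g\e)$.
\end{proof}

Reversing time changes the sign of the velocity. We therefore study, on $[0,T]\times\D$, the equation
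\begin{equation}\label{model}
\p_t\rho+u\cdot\nabla\rho=0,\qquad \rho=\kappa b(x_d)+\varrho,\qquad u=B\varrho ,
\end{equation}
in two cases. In each we specify a background solution and finitely many distinct points $x_j$.

\medskip\noindent
\textbf{Case A} (for Theorem \ref{main}). Here $\kappa=0$, the background is $\bar\rho(T-t)$, and the $x_j$ are the points of $S$. If $\Omega=\T^d$, take $\D=\T^d$ and $R=0$. Otherwise take $\D=\R^d$. Choose a compact $\Sigma\subset\Omega$ whose interior contains the supports of all $\bar\rho(t)$ and the trajectories in (c), and take $R$ from Lemma \ref{domain}.

\medskip\noindent
\textbf{Case B} (for Theorem \ref{RT}). Here $R=0$ and $T=1$. The background is the steady state $\kappa b(x_d)$, with $\kappa\ge1$ chosen in Section \ref{sec:data}. The points satisfy $b'(x_j\cdot\e)>0$. We take $\D=\R^d$, and also allow $\D=\T^d$ when $b(x_d)=x_d$.

\medskip
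Since $B$ is bounded on every $H^m$, the standard energy estimate
$\frac d{dt}\|\varrho\|_{H^m}\le C_m(\kappa+\|\varrho\|_{H^s})\|\varrho\|_{H^m}$ holds for $m\ge s$. Thus $H^\infty$ data have unique local $H^\infty$ solutions, which continue as long as $\|\varrho\|_{H^s}$ is bounded.

Define the pressure by $\nabla p=\kappa b(x_d)\e+(I-\PP)(\varrho\e)$. Then $u=\rho\e-\nabla p+R\varrho$, and so
\begin{equation}\label{gradu}
\nabla u=\e\otimes\nabla\rho-\nabla^2p+\nabla R\varrho,\qquad \Delta p=\e\cdot\nabla\rho .
\end{equation}
Let $X(t,y)$ be the flow of $u$, with $X(0,y)=y$. The material derivative and the linearized operator are
\[
D_t=\p_t+u\cdot\nabla,\qquad L\theta=D_t\theta+B\theta\cdot\nabla\rho .
\]
Unless a time is displayed, norms include the supremum over the time interval under consideration.

\section{Polynomial bounds from a one-sided pressure bound}

\begin{lemma}\label{poly}
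Let $\varrho\in C([0,T'];H^\infty)$ solve \eqref{model}, where $T'\le T$. Suppose that $\nabla^2p\ge-KI$ and, in Case A, that $\|\varrho\|_{L^2}\le K$. Put $M_m=2+\kappa+\|\varrho\|_{H^{s+m}}$. For every integer $m\ge0$ and every $\theta\in C^1([0,T'];H^\infty)$:
\begin{enumerate}
\item[(i)] the spatial derivatives of $X$ and $X^{-1}$ of orders $1,\dots,m+2$ are bounded by $CM_m^A$;
\item[(ii)] $\|\theta\|_{L^2}\le C(1+\|\nabla\rho\|_{L^\infty})(\|\theta(0)\|_{L^2}+\|L\theta\|_{L^2})$;
\item[(iii)] $\|\theta\|_{H^m}\le CM_m^A(\|\theta(0)\|_{H^m}+\|L\theta\|_{H^m})$;
\item[(iv)] $\|\varrho\|_{H^m}\le CM_0^A(1+\|\varrho(0)\|_{H^m})$.
\end{enumerate}
The constants $C$ and $A$ depend only on $m,K,T,\D,R,b$.
\end{lemma}

The point of (iv) is that only $M_0$ appears on the right.

\begin{proof}
In both cases $|\nabla R\varrho|\le C$.

(i) The column $F=\p_iX$ satisfies $F\cdot\nabla\rho(t,X)=\p_i\rho(0,y)$. By \eqref{gradu},
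\[
\p_tF=\p_i\rho(0,y)\,\e-(\nabla^2p)F+(\nabla R\varrho)F .
\]
Hence $\p_t|F|\le C|F|+CM_0$, and $|\nabla X|\le CM_0$. Since $\det\nabla X=1$, also $|(\nabla X)^{-1}|\le CM_0^{d-1}$. So the propagator $\nabla X(t)\nabla X(t')^{-1}$ of the equation $Y'=(\nabla u)Y$ is bounded by $CM_0^d$.

A derivative of $X$ of order $k\ge2$ solves this equation with zero data and a source. The source is a polynomial in $\nabla^2u,\dots,\nabla^ku$ and in derivatives of $X$ of order less than $k$. Duhamel's formula and induction give the bounds for $X$. The chain rule gives those for $X^{-1}$.

(ii) Let $\eta$ solve $D_t\eta=(\nabla u)\eta+B\theta$ with $\eta(0)=0$. Then $D_t\dv\eta=0$, so $\dv\eta=0$. Put $\zeta=\theta+\eta\cdot\nabla\rho$. Since $D_t\nabla\rho=-(\nabla u)^T\nabla\rho$, we have $D_t\zeta=L\theta$. Therefore
\[
\|\zeta\|_{L^2}\le\|\theta(0)\|_{L^2}+T\|L\theta\|_{L^2}.
\]
By \eqref{gradu},
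\[
D_t\eta=\zeta\e-(\nabla^2p)\eta+(\nabla R\varrho)\eta+R\theta-(I-\PP)(\theta\e).
\]
The last term is orthogonal to $\eta$. In Case B, $R\theta=0$. In Case A, $R\theta=R\zeta-R\dv(\varrho\eta)$, where $\|\varrho\eta(t)\|_{L^1}\le K\|\eta(t)\|_{L^2}$ and $L^1\subset H^{-d}$. Pairing with $\eta$ gives, in both cases,
\[
\tfrac{d}{dt}\|\eta(t)\|_{L^2}^2\le C\|\eta(t)\|_{L^2}^2+C\|\zeta(t)\|_{L^2}^2 .
\]
So $\|\eta\|_{L^2}\le C\|\zeta\|_{L^2}$, and (ii) follows from $\theta=\zeta-\eta\cdot\nabla\rho$.

(iii) and (iv). For $m\ge1$ and a tuple $J=(j_1,\dots,j_m)$, let $\p^J=\p_{j_1}\cdots\p_{j_m}$. Let $J_k$ be $J$ with its $k$th entry removed, and define
\[
g_J=D_t\p^J\theta+\sum_{k=1}^m\p_{j_k}u\cdot\nabla\p^{J_k}\theta+(\p^JB\theta)\cdot\nabla\rho .
\]
We claim that
\begin{equation}\label{step}
\|\theta\|_{H^m}\le CM_0^A\Big(\|\theta(0)\|_{H^m}+\|\theta\|_{H^{m-1}}+\max_J\|g_J\|_{L^2}\Big).
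\end{equation}
Let $Z=(\nabla X)\circ X^{-1}$, so that $D_tZ=(\nabla u)Z$. By (i), $|Z|+|Z^{-1}|+|\nabla Z|\le CM_0^A$. For a tuple $I=(i_1,\dots,i_m)$ put
\[
Z_I^J=\prod_{k=1}^mZ_{j_ki_k},\qquad \theta_I=\sum_JZ_I^J\,\p^J\theta .
\]
In $D_t\theta_I$, the terms containing $D_tZ$ cancel the middle sum in $g_J$. Hence
\[
L\theta_I=\sum_JZ_I^Jg_J+\nabla\rho\cdot\sum_J\big(B(Z_I^J\p^J\theta)-Z_I^J\p^JB\theta\big).
\]
We use Calder\'on's commutator estimate (\cite{Ca}; see also \cite[\S3.6]{Ta}):
\[
\|\PP(a\,\p_jF)-a\,\PP\p_jF\|_{L^2}\le C\|a\|_{W^{1,\infty}}\|F\|_{L^2}.
\]
Together with the smoothing property of $R$, it bounds the last sum in $L^2$ by $CM_0^A\|\theta\|_{H^{m-1}}$. Apply (ii) to each $\theta_I$, and recover $\nabla^m\theta$ from the $\theta_I$ using $Z^{-1}$. This proves \eqref{step}.

The Leibniz rule applied to $\p^JL\theta$ gives $\|g_J\|_{L^2}\le C\|L\theta\|_{H^m}+CM_m\|\theta\|_{H^{m-1}}$. So (iii) follows from (ii) and \eqref{step} by induction on $m$.

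Part (iv) is trivial for $m\le s$. For $m>s$ take $\theta=\varrho$, and apply $\p^J$ to $\p_t\varrho+u\cdot\nabla\rho=0$. This shows that $g_J$ is a sum of terms of the forms
\[
\nabla^ku\,\nabla^{m+1-k}\varrho\quad(2\le k\le m-1),\qquad \kappa\, b^{(m+1-k)}\,\nabla^ku\quad(0\le k\le m-1).
\]
To the first kind we apply the Gagliardo--Nirenberg--Moser inequality
\[
\|\nabla^if\,\nabla^lg\|_{L^2}\le C\big(\|f\|_{L^\infty}\|g\|_{H^{i+l}}+\|g\|_{L^\infty}\|f\|_{H^{i+l}}\big),
\]
with $f=\nabla^2u$, $g=\nabla^2\varrho$ and $i+l=m-3$. The second kind is estimated directly. We get $\|g_J\|_{L^2}\le CM_0\|\varrho\|_{H^{m-1}}$, and (iv) follows from \eqref{step} by induction.
\end{proof}

\section{The density at the singular time}\label{sec:data}

\subsection{Parameters and layers}

Put
\[
\eps_n=\exp(-n!),\quad \sigma_n=\frac1{(n+2)!},\quad G_n=\exp(n^3),\quad \delta_n=G_n^{-2},\quad \ell_n=\eps_{n-1}^2,\quad \tau_n=\frac2{G_n\sigma_n^2}.
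\]
These will be the wavelength, tilt, gradient, asymmetry, cutoff length and active time of the $n$th layer. Note that
\[
\eps_{n+1}=\eps_n^{\,n+1},\qquad \exp(-1/\sigma_n)=\eps_{n+2}.
\]
For each fixed $k$, as $n\to\infty$,
\begin{equation}\label{scales}
G_{n+1}^k\eps_n\to0,\qquad \frac{nG_n}{G_{n+1}\sigma_{n+1}^k}\to0 .
\end{equation}
We use the layers with $n>n_0$, where $n_0$ is large. In Case B we set $\kappa=\sigma_{n_0+1}^{-4}$.

\emph{Convention.} Unless stated otherwise, constants $C,c,A$ do not depend on $n$, $n_0$ or $\kappa$. They may depend on the other fixed objects and on orders of differentiation or expansion. The same holds for the threshold in the phrase ``for large $n$''.

Fix an even $\psi\in C_c^\infty((-\frac14,\frac14))$ with $0\le\psi\le1$ and $\psi=1$ on $[-\frac18,\frac18]$. Put $c_0=\int\psi\le\frac12$. Let $f_n$ be the odd $1$-periodic function with
\[
f_n'(\vt)=\frac{\psi(\vt/\delta_n)-c_0\delta_n}{1-c_0\delta_n}\qquad(|\vt|\le\tfrac12).
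\]
Then
\begin{equation}\label{profile}
-\delta_n\le f_n'\le1,\qquad |f_n^{(m)}|\le C\delta_n^{-m}.
\end{equation}
The set $\{f_n'=1\}$ contains $\{\dist(\vt,\Z)\le\delta_n/8\}$ and is contained in $\{\dist(\vt,\Z)\le\delta_n/4\}$.

Fix small disjoint closed balls $Y_j$ centred at the $x_j$, and unit vectors $h_j\perp\e$. In Case B we require $b'(y_d)>0$ on $Y_j$. On $Y_j$ define
\[
\nu_n=\sqrt{1-\sigma_n^2}\;\e+\sigma_nh_j,\qquad \varphi_n(y)=\nu_n\cdot(y-x_j).
\]

\subsection{Cutoffs}

Fix a smooth radial function $0\le\chi_*\le1$, supported in $\{|y|<\frac12\}$ and equal to $1$ on $\{|y|\le\frac14\}$. Given a finite family $\mathcal C_n$ of closed axis-parallel cubes of side $\ell_n$ with disjoint interiors, put
\[
\chi_n(y)=\sum_{Q\in\mathcal C_n}\chi_*\Big(\frac{y-\operatorname{centre}(Q)}{\ell_n}\Big),\qquad
Q_n=\{y:\ \chi_n(y)=1,\ f_n'(\varphi_n(y)/\eps_n)=1\}.
\]
We call $Q_n$ the \emph{core}. Let $\mathcal C_{n_0+1}$ consist of the cubes centred at the $x_j$. For $n>n_0$ we use one of two rules throughout.
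\begin{itemize}
\item \emph{Rule I.} $\mathcal C_{n+1}$ consists of the cubes centred at the $x_j$.
\item \emph{Rule II.} $\mathcal C_{n+1}$ consists of all cubes of the grid $x_j+\ell_{n+1}\Z^d$ contained in $Q_n\cap Y_j$, for all $j$.
\end{itemize}
Put $S_*=\bigcap_{n>n_0}Q_n$.

\begin{lemma}\label{cubes}
For large $n_0$ and all $n>n_0$,
\[
\supp\chi_{n+1}\subset Q_n\subset\supp\chi_n,\qquad |\supp\chi_n|\le C\exp(-n^4/4).
\]
Under Rule I, $S_*=\{x_j\}_j$. Under Rule II, $S_*$ has Hausdorff dimension $d$.
\end{lemma}

\begin{proof}
We have $\ell_{n+1}/(\delta_n\eps_n)\to0$ and $\eps_n/\ell_n\to0$. This gives all the claims under Rule I.

Under Rule II the inclusions hold by definition. In each cube of $\mathcal C_n$, the set $\{f_n'(\varphi_n/\eps_n)=1\}$ lies between two $\eps_n$-periodic families of parallel slabs, of widths $\delta_n\eps_n/4$ and $\delta_n\eps_n/2$. Also $\chi_n=1$ on a ball of radius $\ell_n/4$ in that cube. So each cube of $\mathcal C_n$ contains between $c\delta_n(\ell_n/\ell_{n+1})^d$ and $\delta_n(\ell_n/\ell_{n+1})^d$ cubes of $\mathcal C_{n+1}$, all in its interior. The upper bound gives
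\[
|\supp\chi_n|\le C\ell_{n_0+1}^d\prod_{n_0<i<n}\delta_i\le C\prod_{1\le i<n}\delta_i\le C\exp(-n^4/4).
\]
Define a probability measure on $S_*$ by dividing the mass of each cube equally among the next-generation cubes inside it. By the lower bound, a cube of $\mathcal C_{n+1}$ has mass at most $C_{n_0}\ell_{n+1}^d\exp(Cn^4)$. A ball of radius $r\in[\ell_{n+1},\ell_n]$ meets at most $C(r/\ell_{n+1})^d$ such cubes, so its mass is at most $C_{n_0}r^d\exp(Cn^4)$. Since $r\le\exp(-2(n-1)!)$, this is at most $C_{n_0,\alpha}r^\alpha$ for every $\alpha<d$. The mass distribution principle gives $\dim_HS_*=d$.
\end{proof}

\subsection{The truncated solutions}

Let $\rho_{n_0}$ be the background solution. For $n>n_0$, let $\rho_n$ solve \eqref{model} with
\begin{equation}\label{data}
\rho_n(0)=\rho_{n_0}(0)+\sum_{n_0<i\le n}G_i\,\eps_i\,\chi_i\,f_i(\varphi_i/\eps_i).
\end{equation}
We write $\varrho_n,u_n,p_n,X_n$ for the associated objects. Since $G_i\eps_i\le2^{-i}$ and $\ell_i,\delta_i\ge\eps_i$,
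\begin{equation}\label{databound}
\|\varrho_n(0)\|_{H^m}\le C\eps_n^{-2m}.
\end{equation}
Choose $K_0\ge0$ with $\nabla^2p_{n_0}\ge-K_0I$ and $\|\varrho_{n_0}\|_{L^2}\le K_0$. It does not depend on $n_0$. Indeed, in Case A the background is fixed, and in Case B we may take $K_0=0$ because $b'\ge0$.

We always use Lemma \ref{poly} with $K=K_0+2$. Its $L^2$ hypothesis in Case A holds for every $\rho_n$, by \eqref{data} and conservation of the $L^2$ norm.

\begin{proposition}\label{induction}
If $n_0$ is large, then for every $n\ge n_0$ the solution $\rho_n$ exists on $[0,T]$ and satisfies:
\begin{enumerate}
\item[(H1)] $\nabla^2p_n\ge-(K_0+1-2^{-n})I$;
\item[(H2)] $\|\varrho_n\|_{H^s}\le\eps_n^{-s}$ and $\|\nabla\rho_n\|_{L^\infty}+\|\nabla u_n\|_{L^\infty}\le nG_n$;
\item[(H3)] if $n>n_0$, $y\in Q_n$ and $0\le t\le\tau_n$, then at $(t,X_n(t,y))$, with $\nu_n=\nu_n(y)$,
\[
|\nabla\rho_n-G_n\nu_n|+|\nabla u_n-G_n(\Pi_{\nu_n}\e)\otimes\nu_n|\le G_n\sigma_n^{10}.
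\]
\end{enumerate}
\end{proposition}

For $n=n_0$ large this is clear; in Case B we use $\kappa/G_{n_0}\to0$. The next section proves the inductive step.

\section{Adding one layer}

Assume the conclusion of Proposition \ref{induction} for some $n\ge n_0$. In this section $\rho,\varrho,u,p,X,D_t,L$ refer to $\rho_n$, and $\eps=\eps_{n+1}$.

We write $F\lesssim F'$ if $F\le C\eps_n^{-A}F'$, and $O(\eps^k)$ for a function whose supremum norm is $\lesssim\eps^k$. Since $\eps_n=\eps^{1/(n+1)}$, each particular bound $F\lesssim\eps^k$ implies $F\le\eps^{k-1/4}$ for large $n$.

A function is \emph{slow} if it and each of its spatial derivatives is $\lesssim1$. Such statements always concern families indexed by $n$ and $n_0$. We have $\kappa,G_{n+1},\delta_{n+1}^{-1},\ell_{n+1}^{-1}\lesssim1$. By (H1), (H2), \eqref{databound} and Lemma \ref{poly}(iv),
\[
\|\varrho\|_{H^m}\lesssim1\quad\text{for every }m .
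\]
Thus $\nabla\rho$, $u$, $\nabla X$ and $\nabla(X^{-1})$ are slow, and the factor $CM_m^A$ in Lemma \ref{poly}(iii) is $\lesssim1$.

\subsection{Phase and amplitude}

Define the space-time sets
\[
\mathcal N=\{(t,X(t,y)):0\le t\le T,\ y\in\textstyle\bigcup_jY_j\},\qquad
\mathcal T_n=\{(t,X(t,y)):0\le t\le T,\ y\in\supp\chi_{n+1}\}.
\]
On $\mathcal N$ put
\[
\chi=\chi_{n+1}\circ X^{-1},\qquad \varphi=\varphi_{n+1}\circ X^{-1},\qquad \xi=\nabla\varphi,\qquad \gamma=\nabla\rho\cdot\Pi_\xi\e .
\]
Define $E$ by $D_tE=-\gamma E$ and $E(0)=1$. Note that $D_t\xi=-(\nabla u)^T\xi$ and $\xi(0)=\nu_{n+1}$. The functions $\chi$, $\xi$, $|\xi|^{-1}$, $\gamma$ and $\log E$ are slow on $\mathcal N$.

\begin{lemma}\label{ray}
For large $n_0$, we have $E|\xi|\le C$ on $\mathcal N$. On $\mathcal T_n$ the following hold.
\begin{enumerate}
\item[(i)] If $n>n_0$, there is $t_*\le\tau_n$ such that $\e\cdot\xi\ge0$ for $t\le t_*$, and $E|\xi|\le C\eps_{n+2}$ for $t\ge t_*$.
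\item[(ii)] If $n=n_0$, then $\e\cdot\xi\ge0$ for all $t$. In Case B, also $E|\xi|\le\eps_{n+2}$ at $t=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{gradu},
\[
D_t\log(E|\xi|)=-\gamma-\hat\xi\cdot(\nabla u)\hat\xi
=-\big(\Delta p-\hat\xi\cdot(\nabla^2p)\hat\xi\big)-\hat\xi\cdot(\nabla R\varrho)\hat\xi .
\]
The expression in large parentheses is the trace of $\nabla^2p$ on $\xi^\perp$, so it is at least $-(d-1)K$. Therefore
\begin{equation}\label{rayineq}
D_t\log(E|\xi|)\le C ,
\end{equation}
which proves the first claim.

(i) Fix a trajectory starting in $\supp\chi_{n+1}\cap Y_j$, which is a subset of $Q_n$. Write $G,\sigma,\nu$ for $G_n,\sigma_n,\nu_n$, and put
\[
\beta=\sqrt{1-\sigma^2},\qquad \mu=\sigma\e-\beta h_j .
\]
Then $\nu,\mu$ are orthonormal, $\e=\beta\nu+\sigma\mu$, and $\Pi_\nu\e=\sigma\mu$. Since $\sigma_{n+1}=\sigma/(n+3)$, we can write
\[
\nu_{n+1}=\lambda(z_0\nu+\mu),\qquad \lambda=(1+z_0^2)^{-1/2}\in[\sigma/2,\sigma],\qquad \frac1{2\sigma}\le z_0\le\frac2\sigma .
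\]
By (H3), the matrix $(\nabla u)^T$ differs from $G\sigma\,\nu\otimes\mu$ by at most $G\sigma^{10}$ for $t\le\tau_n$. With this constant matrix, the solution of the equation for $\xi$ would be
\[
\xi^0(t)=\lambda(z(t)\nu+\mu),\qquad z(t)=z_0-G\sigma t .
\]
Let $t_*=z_0/(G\sigma)\le\tau_n$. On $[0,t_*]$ we have $\sigma/2\le|\xi^0|\le1$. The constant-coefficient propagator $I-(t-t')G\sigma\,\nu\otimes\mu$ has norm at most $3/\sigma$ there. Duhamel's formula on $[0,t_*]$ gives
\[
\sup|\xi-\xi^0|\le\tau_n\cdot\frac3\sigma\cdot G\sigma^{10}\sup|\xi|=6\sigma^7\sup|\xi| ,
\]
so $|\xi-\xi^0|\le12\sigma^7$. Since $\e\cdot\xi^0=\lambda(\beta z+\sigma)\ge\sigma^2/2$, we get $\e\cdot\xi>0$ on $[0,t_*]$.

On the same interval $|\Pi_\xi-\Pi_{\xi^0}|\le C\sigma^6$, and $\nu\cdot\Pi_{\xi^0}\e=(\beta-\sigma z)/(1+z^2)$. So (H3) gives
\[
\Big|\gamma-G\,\frac{\beta-\sigma z}{1+z^2}\Big|\le CG\sigma^6 .
\]
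Integrating with $dt=-dz/(G\sigma)$, we obtain
\[
\Big|\log E(t_*)+\frac\beta\sigma\arctan z_0-\frac12\log(1+z_0^2)\Big|\le C\sigma^4 .
\]
Also $|\xi^0(t_*)|=(1+z_0^2)^{-1/2}$, and $\beta\arctan z_0\to\pi/2>1$. Hence for large $n$,
\[
\log(E|\xi|)(t_*)\le-\frac\beta\sigma\arctan z_0+C\sigma^4\le-\frac1\sigma=\log\eps_{n+2}.
\]
By \eqref{rayineq}, $E|\xi|\le C\eps_{n+2}$ on all of $[t_*,T]$.

(ii) In Case A we use $|D_t\hat\xi|\le|\nabla u|$. As $n_0\to\infty$, the angle between $\xi(0)$ and $\e$ tends to zero, and $\supp\chi_{n_0+1}$ shrinks to the points $x_j$. By \eqref{angle} and continuity, the angle stays below $\pi/2$.

In Case B, $u=0$ and $\xi=\nu_{n_0+1}$. So $\gamma=\kappa b'\sigma_{n_0+1}^2\ge c\,\sigma_{n_0+1}^{-2}\ge1/\sigma_{n_0}$, which gives the claim.
\end{proof}

\subsection{Oscillatory profiles}

Let $\langle\cdot\rangle$ denote the mean over $\vt\in\R/\Z$. Let $\cP$ be the class of smooth profiles $U(t,x,\vt)$, supported in $\mathcal T_n\times\R/\Z$, such that $\langle U\rangle=0$ and
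\[
|\p_{x,\vt}^\alpha U(t,x,\vt)|\lesssim E(t,x)\quad\text{pointwise, for every }\alpha .
\]
The weight $E$ will ensure that all oscillatory corrections are damped along with the leading one. The class has three closure properties.
\begin{itemize}
\item It is closed under $\nabla_x$, $\p_\vt$, the mean-zero primitive $\p_\vt^{-1}$, and multiplication by slow functions.
\item If $U,U'\in\cP$, then $UU'-\langle UU'\rangle\in\cP$ and $\|\langle UU'\rangle\|_{H^m}\lesssim1$. This holds because $E\lesssim1$ and the time slices of $\mathcal T_n$ have bounded measure.
\item If $F\in\cP$, then the solution of $D_tU+\gamma U=F$, $U(0)=0$, lies in $\cP$. Indeed, $D_t(U/E)=F/E$, and $\log E$, $\nabla X$ and $\nabla(X^{-1})$ are slow.
\end{itemize}
Write $[U](t,x)=U(t,x,\varphi(t,x)/\eps)$, extended by zero outside $\mathcal T_n$. On profiles, $\nabla$, $\dv$ and $D_t$ act at fixed $\vt$. Thus
\[
\nabla[U]=[\nabla U]+\eps^{-1}\xi[\p_\vt U],\qquad D_t[U]=[D_tU].
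\]
For $U\in\cP$ and integers $m\ge0$,
\begin{equation}\label{osc}
\|[U]\|_{H^m}\lesssim\eps^{-m},\qquad \|[U]\|_{H^{-m}}\lesssim\eps^m .
\end{equation}
The first bound is immediate. For the second, iterate the identity $[U]=\eps(\dv[F]-[\dv F])$, where $F=\xi|\xi|^{-2}\p_\vt^{-1}U\in\cP^d$.

\begin{lemma}\label{symbol}
There are linear maps $B_i:\cP\to\cP^d$, with $B_0U=U\,\Pi_\xi\e$, such that for $U\in\cP$, $k\ge1$ and $m\ge0$,
\[
\Big\|\PP([U]\e)-\sum_{i=0}^{k-1}\eps^i[B_iU]\Big\|_{H^m}+\|R[U]\|_{H^m}\lesssim\eps^{k-m}.
\]
\end{lemma}

\begin{proof}
The bound for $R$ follows from \eqref{osc}. Put $w_{-1}=0$ and $q_{-1}=0$. Define $q_i\in\cP$ and $B_iU=w_i\in\cP^d$ recursively by
\begin{align*}
\p_\vt q_i&=|\xi|^{-2}\big(\mathbf 1_{i=0}\,U\,\e\cdot\xi-\xi\cdot\nabla q_{i-1}+\p_\vt^{-1}\dv w_{i-1}\big),\\
w_i&=\mathbf 1_{i=0}\,U\e-\nabla q_{i-1}-\xi\,\p_\vt q_i .
\end{align*}
Then $w_0=U\Pi_\xi\e$ and $\xi\cdot\p_\vt w_i+\dv w_{i-1}=0$. So $w=\sum_{i=0}^k\eps^i[w_i]$ and $q=\sum_{i=0}^k\eps^{i+1}[q_i]$ satisfy
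\[
[U]\e=w+\nabla q-\eps^{k+1}[\nabla q_k],\qquad \dv w=\eps^k[\dv w_k].
\]
Hence $\PP([U]\e)-w=-(I-\PP)w-\eps^{k+1}\PP[\nabla q_k]$. Splitting into frequencies above and below $1$ gives
\[
\|(I-\PP)w\|_{H^m}\le C\|\dv w\|_{H^m}+C\|w\|_{H^{-k}}.
\]
Now apply \eqref{osc}, which also bounds the extra term $\eps^k[w_k]$.
\end{proof}

\subsection{Approximate solutions}

Put $U_1=G_{n+1}\chi Ef_{n+1}(\vt)$, which lies in $\cP$, and $V_1=0$. At $t=0$, the function $\eps[U_1]$ is exactly the new layer in \eqref{data}.

\begin{lemma}\label{WKB}
For $j\ge2$ there are $U_j\in\cP$ and functions $V_j(t,x)$, all vanishing at $t=0$, with $\|V_j\|_{H^m}\lesssim1$ for every $m$, such that for every $N\ge1$,
\[
\theta^N=\sum_{j=1}^N\eps^j([U_j]+V_j)\qquad\text{satisfies}\qquad
\|L\theta^N+B\theta^N\cdot\nabla\theta^N\|_{L^2}\lesssim\eps^{N+1}.
\]
\end{lemma}

\begin{proof}
Given such coefficients, put $W_j=\sum_{i=0}^{j-1}B_iU_{j-i}$ and $v_j=W_j+BV_j$. By Lemma \ref{symbol},
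\begin{equation}\label{Bexp}
\Big\|B\theta^N-\sum_{j=1}^N\eps^j([W_j]+BV_j)\Big\|_{H^m}\lesssim\eps^{N+1-m}.
\end{equation}
The same holds with $\PP(\,\cdot\,\e)$ in place of $B$. Since $|\nabla\rho|+|\nabla\theta^N|\lesssim1$, it suffices to cancel the coefficient of each $\eps^j$, $j\le N$, in the residual. With all indices positive, this means
\begin{equation}\label{orderj}
D_tU_j+W_j\cdot\nabla\rho+LV_j+\sum_{i+l=j}v_i\cdot\nabla(U_l+V_l)+\sum_{i+l=j+1}(\xi\cdot v_i)\,\p_\vt U_l=0 .
\end{equation}
We have $\xi\cdot B_0U=0$ for every $U$. In particular $\xi\cdot v_1=0$. So for $j=1$ the equation is $D_tU_1+\gamma U_1=0$, which holds. For $j\ge2$ it takes the form
\[
D_tU_j+\gamma U_j+LV_j+(\xi\cdot BV_j)\,\p_\vt U_1+F_j=0,
\]
where $F_j$ depends only on the $U_l,V_l$ with $l<j$.

The source $F_j$ is a sum of elements of $\cP$, products of two elements of $\cP$, and the $\vt$-independent terms $BV_i\cdot\nabla V_l$. Hence $F_j-\langle F_j\rangle\in\cP$, and $\|\langle F_j\rangle\|_{H^m}\lesssim1$ for all $m$. We solve, in this order and with zero initial data,
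\[
LV_j=-\langle F_j\rangle,\qquad D_tU_j+\gamma U_j=-(F_j-\langle F_j\rangle)-(\xi\cdot BV_j)\,\p_\vt U_1 .
\]
The first is a linear transport equation with a perturbation bounded on each $H^m$, so it is solvable on $[0,T]$. Lemma \ref{poly}(iii) gives $\|V_j\|_{H^m}\lesssim1$. The right side of the second equation then lies in $\cP$, so $U_j\in\cP$.
\end{proof}

By \eqref{osc}, $\|\theta^N\|_{H^m}\lesssim\eps^{1-m}$. Put
\[
a=[\p_\vt U_1]=G_{n+1}\,\chi\,E\,f_{n+1}'(\varphi/\eps).
\]
By Lemma \ref{ray}, $|a\xi|\le CG_{n+1}$.

Let $N\ge s+1$. Suppose that $\rho_{n+1}$ exists on an interval $[0,T']\subset[0,T]$ and satisfies there
\begin{equation}\label{close}
\|\rho_{n+1}-\rho-\theta^N\|_{H^s}\le\eps^2 .
\end{equation}
Using \eqref{Bexp} with $m=s$, for both $B$ and $\PP(\,\cdot\,\e)$, we obtain
\begin{equation}\label{leading}
\begin{aligned}
\nabla(\rho_{n+1}-\rho)&=a\,\xi+O(\eps),\\
u_{n+1}-u&=\eps[U_1]\,\Pi_\xi\e+O(\eps^2),\\
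\nabla(u_{n+1}-u)&=a\,(\Pi_\xi\e)\otimes\xi+O(\eps),\\
\nabla^2(p_{n+1}-p)&=a\,(\e\cdot\xi)\,\hat\xi\otimes\hat\xi+O(\eps).
\end{aligned}
\end{equation}
The error in the first line is also $\lesssim\eps$ in $L^2$.

Where $\e\cdot\xi\ge0$, \eqref{profile} gives $a\,(\e\cdot\xi)\ge-CG_{n+1}\delta_{n+1}=-C/G_{n+1}$. At all other points of $\mathcal T_n$, Lemma \ref{ray} gives $|a\xi|\le CG_{n+1}\eps_{n+2}$. So for large $n$, depending on $N$, the bound \eqref{close} implies
\begin{gather}
\nabla^2(p_{n+1}-p)\ge-2^{-n-1}I,\label{hess}\\
\|\varrho_{n+1}\|_{H^s}\le\eps^{-s},\qquad \|\nabla\rho_{n+1}\|_{L^\infty}+\|\nabla u_{n+1}\|_{L^\infty}\le nG_n+CG_{n+1}+1\le(n+1)G_{n+1}.\label{size}
\end{gather}

\subsection{The exact solution}

\begin{lemma}\label{exact}
For every $m\ge s$ there are $N=N(m)\ge s+1$ and $n(m)$, independent of $n_0$, with the following property. If $n\ge n(m)$, then $\rho_{n+1}$ exists on $[0,T]$ and
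\[
\|\rho_{n+1}-\rho-\theta^N\|_{H^m}\le\eps^2 .
\]
\end{lemma}

\begin{proof}
Put $\omega=\rho+\theta^N-\rho_{n+1}$, so that $\omega(0)=0$. Consider an interval $[0,T']$ on which $\rho_{n+1}$ exists and $\|\omega\|_{H^m}\le\eps^2$. By \eqref{hess} and \eqref{size}, Lemma \ref{poly} applies there to $\rho_{n+1}$, with $M_0\le2\eps^{-s}$.

Part (iv) of that lemma and \eqref{databound} give $\|\varrho_{n+1}\|_{H^{2m}}\le C\eps^{-A_1}$. Here $A_1\ge2m$ depends on $m$ but \emph{not on $N$}. Consequently
\[
\|\omega\|_{H^{2m}}\lesssim\eps^{-A_1}.
\]
Let $L'$ be the linearized operator at $\rho_{n+1}$. Subtracting the equations gives
\[
L'\omega=(L\theta^N+B\theta^N\cdot\nabla\theta^N)-B\omega\cdot\nabla\omega .
\]
By \eqref{size}, $\|\nabla\rho_{n+1}\|_{L^\infty}\lesssim1$. So Lemmas \ref{poly}(ii) and \ref{WKB} give
\[
\|\omega\|_{L^2}\lesssim\eps^{N+1}+\eps^2\|\omega\|_{L^2}.
\]
For large $n$ the last term is absorbed. Choose $N\ge\max(A_1+4,s+1)$. Interpolation gives
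\[
\|\omega\|_{H^m}^2\le C\|\omega\|_{L^2}\|\omega\|_{H^{2m}}\lesssim\eps^5 .
\]
Thus $\|\omega\|_{H^m}\le\eps^2/2$ for large $n$, uniformly in $T'$. Continuity in time and the continuation criterion of Section \ref{sec:model} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{induction}]
Take $n_0\ge n(s)$ and use Lemma \ref{exact} with $m=s$. The order $N=N(s)$ is fixed, so every largeness condition below holds once $n_0$ is large. Properties (H1) and (H2) for $n+1$ follow from \eqref{hess} and \eqref{size}.

For (H3), let $y\in Q_{n+1}$ and $x(t)=X_{n+1}(t,y)$. The old label $y(t)=X(t,\cdot)^{-1}(x(t))$ satisfies
\[
y'(t)=(\nabla X(t,y(t)))^{-1}(u_{n+1}-u)(t,x(t))=O(\eps).
\]
So $(t,x(t))$ stays in $\mathcal N$, and $\chi(t,x(t))=1+O(\eps)$. Since $\xi\cdot\Pi_\xi\e=0$, the second line of \eqref{leading} gives
\[
\tfrac d{dt}\varphi(t,x(t))=\xi\cdot(u_{n+1}-u)=O(\eps^2).
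\]
As $|f_{n+1}''|\lesssim1$, it follows that $f'_{n+1}(\varphi/\eps)=1+O(\eps)$ along $x(t)$. Hence $a=G_{n+1}E+O(\eps)$ there.

By (H2), $|\gamma|+|\nabla u|\le nG_n$, and by \eqref{scales}, $nG_n\tau_{n+1}\to0$. So on $\mathcal N$, for $t\le\tau_{n+1}$,
\[
|E-1|+|\xi-\nu_{n+1}|\le CnG_n\tau_{n+1}.
\]
By \eqref{leading}, the left side of (H3) for $n+1$ is therefore at most
\[
nG_n+CG_{n+1}\,nG_n\tau_{n+1}+1\le CnG_n\sigma_{n+1}^{-2}.
\]
By \eqref{scales}, this is at most $G_{n+1}\sigma_{n+1}^{10}$.
\end{proof}

\section{Proofs of the theorems}

\subsection{The limit solution}

Fix $m\ge s$. For $n\ge\max(n_0,n(m))$, write
\[
\rho_{n+1}-\rho_n=\Theta_n^{\rm osc}+\Theta_n^{\rm rem},\qquad \Theta_n^{\rm osc}=\sum_{j=1}^{N(m)}\eps_{n+1}^j[U_j].
\]
The first term is supported in $\mathcal T_n$. By Lemmas \ref{WKB} and \ref{exact}, and since $V_1=0$, we have $\|\Theta_n^{\rm rem}\|_{H^m}\lesssim\eps_{n+1}^2$.

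If $n>n_0$ and $t\ge\tau_n$, Lemma \ref{ray} gives $E\lesssim\eps_{n+2}=\eps_{n+1}^{\,n+2}$ on $\mathcal T_n$. By the definition of $\cP$, then, $\|\Theta_n^{\rm osc}(t)\|_{H^m}\lesssim\eps_{n+1}^{\,n+3-m}$. After increasing $n(m)$, we get
\begin{equation}\label{small}
\|\Theta_n^{\rm rem}(t)\|_{H^m}\le\eps_{n+1}\quad(0\le t\le T),\qquad
\|\Theta_n^{\rm osc}(t)\|_{H^m}\le\eps_{n+1}\quad(n>n_0,\ \tau_n\le t\le T).
\end{equation}
In Case B, the second bound also holds for $n=n_0\ge n(m)$ at $t=1$, by Lemma \ref{ray}(ii). We take $n_0\ge n(s)$.

\medskip\noindent
\emph{Convergence.} Since $\tau_n\to0$, \eqref{small} shows that $\varrho_n$ converges in $C([t_0,T];H^m)$ for all $t_0>0$ and all $m$. Call the limit $\varrho_\infty$. Then $\rho_\infty=\kappa b(x_d)+\varrho_\infty$ solves \eqref{model} on $(0,T]$. By the equation, it is also smooth in time.

For $2\le q<\infty$, \eqref{close}, \eqref{leading} and Lemma \ref{cubes} give, on all of $[0,T]$,
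\begin{equation}\label{W1q}
\|\rho_{n+1}-\rho_n\|_{W^{1,q}}\le CG_{n+1}\exp\Big(-\frac{(n+1)^4}{4q}\Big)+C\eps_{n+1}^{1/2},\qquad \|u_{n+1}-u_n\|_{L^\infty}\le\eps_{n+1}^{1/2}.
\end{equation}
Both bounds are summable over $n\ge n_0$, and the sums tend to $0$ as $n_0\to\infty$. So $\varrho_\infty\in C([0,T];W^{1,q})$, and $\|\rho_\infty-\rho_{n_0}\|_{W^{1,q}}\to0$ as $n_0\to\infty$. The velocities $u_n$ are uniformly bounded, so
\begin{equation}\label{speed}
|X_n(t,y)-y|\le Ct .
\end{equation}

\medskip\noindent
\emph{Regularity away from $S_*$.} Let $Y$ be a ball whose closure misses $S_*$. The compact sets $\supp\chi_n$ decrease to $S_*$. By \eqref{speed}, $\mathcal T_n$ therefore misses $[0,\tau_n]\times Y$ for all but finitely many $n$. By \eqref{small}, $\rho_n$ converges in $C([0,T];H^m(Y))$ for every $m$. So all spatial derivatives of $\rho_\infty$ are continuous away from $\{0\}\times S_*$.

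\medskip\noindent
\emph{The rate.} Let $n>n_0$ and $\tau_{n+1}\le t\le\tau_n$. Summing \eqref{small}, with $m=s$, over the indices from $n+1$ on gives $\|\nabla(\rho_\infty-\rho_{n+1})(t)\|_{L^\infty}\le1$. By \eqref{gradu} and \eqref{hess},
\[
\e\cdot\nabla(\rho_{n+1}-\rho_n)=\Delta(p_{n+1}-p_n)\ge-1 .
\]
If $y\in S_*$, then $y\in Q_n$, and (H3) gives $\e\cdot\nabla\rho_\infty(t,X_n(t,y))\ge G_n/2$.

Let $\mathcal U$ be an open set that meets $S_*$. By \eqref{speed} and (H2), for all but finitely many $n$,
\[
\tfrac12G_n\le\|\nabla\rho_\infty(t)\|_{L^\infty(\mathcal U)}\le(n+1)G_{n+1}+1\qquad(\tau_{n+1}\le t\le\tau_n).
\]
The logarithms of both bounds differ from $n^3$ by at most $Cn^2$, and so does $\log(1/t)$. Also $G_n(\tau_n-\tau_{n+1})\ge\sigma_n^{-2}$. Therefore
\begin{equation}\label{rate}
\|\nabla\rho_\infty(t)\|_{L^\infty(\mathcal U)}=t^{-1+o(1)}\quad\text{as }t\downarrow0,\qquad \int_0^T\|\nabla\rho_\infty(t)\|_{L^\infty(\mathcal U)}\,dt=\infty .
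\end{equation}

\subsection{Proof of Theorem \ref{main}}

Use Case A, with $\bar\rho=0$ if no background is given. Suppose first that $\Omega\subset\R^d$. The support of $\rho_n(t)$ lies in
\[
X_n\big(t,\ \supp\rho_{n_0}(0)\cup\supp\chi_{n_0+1}\big).
\]
The background velocity is a fixed Lipschitz field. By \eqref{W1q} and Gronwall's inequality, $\sup_n\|X_n-X_{n_0}\|_{L^\infty}\to0$ as $n_0\to\infty$. Also $\supp\chi_{n_0+1}$ shrinks to $S$. So for large $n_0$, all $\rho_n(t)$ and $\rho_\infty(t)$ are supported in one compact subset of the interior of $\Sigma$.

By Lemma \ref{domain}, $\rho(t)=\rho_\infty(T-t)$ is then a smooth solution of \eqref{IPM} in $\Omega$ on $[0,T)$. When $\Omega=\T^d$ this is immediate.

Under Rule I we have $S_*=S$. Part (a) is \eqref{rate}. Parts (b) and (c) were proved in the preceding subsection for $q\ge2$, and follow for $q<2$ from the compact support. Rule II and Lemma \ref{cubes} give (d). \qed

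\subsection{Proof of Theorem \ref{RT}}

Use Case B and Rule I. We may assume $m\ge s$. Take $n_0\ge n(m)$. By \eqref{small} and the sentence after it,
\[
\|\varrho_\infty(1)\|_{H^m}\le2\sum_{n\ge n_0}\eps_{n+1},
\]
which tends to $0$ as $n_0\to\infty$. The function
\[
\rho(t,x)=\kappa^{-1}\rho_\infty(1-t/\kappa,x),\qquad 0\le t<\kappa,
\]
solves \eqref{IPM} with datum $b(x_d)+\kappa^{-1}\varrho_\infty(1)$. By \eqref{rate}, it blows up at time $\kappa$ at the stated rate.

For the channel, take $\D=\T^d$ and $b(x_d)=x_d$. Let $r(x',x_d)=(x',-x_d)$. Use two points, $x_1$ inside the channel and $x_2=rx_1$, with $h_2=-h_1$. Then $\varphi_n\circ r=-\varphi_n$ and $\chi_n\circ r=\chi_n$. Since $f_n$ is odd, the data $\varrho_n(0)$ are odd in $x_d$.

Equation \eqref{model} is invariant under $\varrho\mapsto-\varrho\circ r$. By uniqueness, every $\varrho_n$ is odd in $x_d$, and hence so is $\varrho_\infty$. The vertical velocity is then odd and periodic, so it vanishes at $x_d=0$ and $x_d=\pi$. Restricting to the channel completes the proof. \qed

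\begin{remark}[Wedges]\label{wedge}
In \cite{De} the wedge is symmetric about the direction of gravity, has half-opening $\phi_0<\pi/2$, and the density is even. Our solutions can be chosen in that class. Take $\bar\rho=0$ and two mirror-image points $x_1,x_2$, with mirror-image vectors $h_1,h_2$. The data \eqref{data} are even. By uniqueness in $\Omega$, each $\rho_n$ is even, and so is the limit.

The stream function is then odd, and it is harmonic near the vertex and near infinity. In those regions it is a series in $r^{\pm k\pi/\phi_0}\sin(k\pi\phi/\phi_0)$, $k\ge1$, in polar coordinates $(r,\phi)$. Since $\pi/\phi_0>2$, both $\nabla u$ and $\nabla\rho$ lie in all the scale-invariant H\"older spaces of \cite{De} for $t<T$.
\end{remark}

\end{document}
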